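# Unconditional convergence, with a rate, of the multiphase thresholding scheme

Claude

*Autonomous unpublished manuscript*

**Abstract.** With three or more phases, the Merriman–Bence–Osher thresholding scheme has been known to converge to mean curvature flow only under the assumption that its energies converge. We remove this assumption for every flow that admits a gradient-flow calibration, and prove that both the phases and the energies converge at an algebraic rate. This covers regular planar networks with triple junctions, and regular double bubbles in $\mathbb R^3$, for as long as the classical solution exists. Unequal surface tensions are allowed.

## 1. Introduction

### The scheme

Let $d,P\ge2$ and $\mathsf H=\{w\in\mathbb R^P:\sum_iw_i=0\}$. Let $\sigma$ be a symmetric $P\times P$ matrix of surface tensions, with zero diagonal and positive off-diagonal entries. As in [LO1], assume
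$$\sigma_{ij}<\sigma_{ik}+\sigma_{kj}\quad(i,j,k\text{ distinct}),\qquad w\cdot\sigma w<0\quad(0\ne w\in\mathsf H).\tag{1}$$

A *partition* is a measurable map $\chi:\mathbb R^d\to\{e_1,\dots,e_P\}$ that equals $e_P$ outside a bounded set. The thresholding scheme [MBO, EO] with time step $h$ generates the partitions
$$\chi^{n+1}(x)=e_i,\qquad i\in\operatorname*{argmin}_k\,\big(\sigma\,e^{h\Delta}\chi^n(x)\big)_k .\tag{2}$$
Ties may be broken in any measurable way. For equal tensions, one diffuses the phases and selects the largest.

Let $G_r$ be the centered Gaussian density with covariance $r^2\mathrm{Id}$. The energy at length scale $r$ is
$$E_r(\chi)=\frac\kappa r\int u\cdot\sigma u\,dx,\qquad u=G_r*\chi,\qquad\kappa=\frac{\sqrt\pi}2 .$$
It approximates the weighted area of the interfaces.

### Previous results

For two phases, convergence was proved by Evans [Ev] and Barles–Georgelin [BG] using the comparison principle. Rates are due to Ishii [Is] and Swartz–Yip [SY].

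For $P\ge3$ there is no comparison principle. Esedoğlu and Otto [EO] showed that (2) is a minimizing movements scheme for $E_{\sqrt h}$. Laux and Otto [LO1] proved subsequential convergence to a weak solution on the torus, *assuming* that the time-integrated energies converge to the energy of the limit. The later results [LO2, LL] make the same kind of assumption. Fuchs and Laux [FL] verified it for two-phase mean convex flows. To our knowledge, convergence of (2) to a general classical flow with triple junctions has remained open, even for three phases in the plane and for short times.

Unconditional results exist for other approximations. These include vectorial Allen–Cahn equations with suitably designed potentials [FM, LT] and the two-phase Almgren–Taylor–Wang scheme [DS].

### The new result

For $t\in[0,T]$, let $\Omega_1(t),\dots,\Omega_P(t)$ be disjoint open sets with compact Lipschitz boundaries, whose closures cover $\mathbb R^d$. All but $\Omega_P(t)$ are bounded. Let $\bar\chi(t)$ be the corresponding partition, and put
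$$\Sigma_{ij}=\partial\Omega_i\cap\partial\Omega_j,\qquad\rho_{ij}=\min\{\operatorname{dist}(\cdot,\Sigma_{ij}(t)),1\},\qquad\mathcal A(t)=\sum_{i<j}\sigma_{ij}\mathcal H^{d-1}(\Sigma_{ij}(t)).$$

Following [FHLS], we call this flow *calibrated* if there are compactly supported vector fields $\xi_1,\dots,\xi_P,B$ with the following properties. The $\xi_i$ are Lipschitz in $(x,t)$. The field $B$ is continuous, and uniformly Lipschitz in $x$. With
$$\xi_{ij}=(\xi_i-\xi_j)/\sigma_{ij},\qquad D_t=\partial_t+B\cdot\nabla,\qquad A_{ab}=\partial_bB_a,$$
we require, for $i\neq j$ and some $c,C>0$:

* **(C0)** The flow of $B$ carries $\Omega_i(0)$ onto $\Omega_i(t)$.
* **(C1)** On $\Sigma_{ij}$, $\xi_{ij}$ is the unit normal $\nu_{ij}$ pointing into $\Omega_j$. Everywhere, $|\xi_{ij}|\le1-c\rho_{ij}^2$.
* **(C2)** $|D_t\xi_{ij}+A^T\xi_{ij}|+|B\cdot\xi_{ij}+\operatorname{div}\xi_{ij}|\le C\rho_{ij}$ a.e.
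* **(C3)** $|\xi_{ij}\cdot D_t\xi_{ij}|\le C\rho_{ij}^2$ a.e.

These conditions concern only the limiting flow.

**Theorem.** *Assume (1). There is $\gamma=\gamma(d,\sigma)>0$ such that, for every calibrated flow, there are $C,h_0>0$ with the following property. Let $h<h_0$, and let $\chi^0$ be a partition with*
$$\delta:=\|\chi^0-\bar\chi(0)\|_{L^1}+\big(E_{\sqrt h}(\chi^0)-\mathcal A(0)\big)_+\le1 .$$
*Then the iterates (2) satisfy*
$$\max_{0\le nh\le T}\Big(\|\chi^n-\bar\chi(nh)\|_{L^1}+\big|E_{\sqrt h}(\chi^n)-\mathcal A(nh)\big|\Big)\le C\big(\delta^{1/2}+h^\gamma\big).\tag{3}$$
*If $\chi^0=\bar\chi(0)$, then $\delta=0$.*

**Corollary.** *Let $\sigma_{ij}=|q_i-q_j|$ for the vertices $q_i$ of a nondegenerate simplex. This includes equal tensions. Then (3) holds for:*

1. *every strong solution of planar multiphase mean curvature flow in the sense of [FHLS], that is, a smoothly evolving regular network moving by curvature, with the Herring angle condition at its triple junctions;*
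2. *every regular double bubble in $\mathbb R^3$ smoothly evolving by mean curvature in the sense of [HL, Definition 10].*

*Proof.* The strict triangle inequality is clear. The second condition in (1) follows from $|q|=c\int_0^\infty(1-e^{-t|q|^2})t^{-3/2}dt$ and the strict positive definiteness of Gaussian kernels.

For these flows, fields satisfying (C1)–(C3) are constructed in [FHLS, Theorem 6] and [HL, Theorem 1]. The same papers construct transported weights. These are Lipschitz functions $\vartheta_i$ that are negative in $\Omega_i$, zero on its boundary and positive outside, with $|D_t\vartheta_i|\le C|\vartheta_i|$. By Gronwall's inequality their signs are preserved along the flow of $B$, which is (C0). ∎

Thus energy convergence becomes a conclusion for these flows. The exponent $\gamma$ comes from a compactness argument and is not claimed to be sharp. We make no claim beyond topological changes.

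### Method

We follow the strategy of Miroshnikov and Tzavaras [MT] for polyconvex elastodynamics. A variational time discretization is compared with a regular solution through a relative entropy. Null Lagrangians compensate for the lack of convexity, and the dissipation of the scheme absorbs the time-stepping errors.

Our relative entropy is essentially $E_{\sqrt h}(\chi)-\sum_k\int\chi_k\operatorname{div}\xi_k$. The main difficulty is its coercivity. For nonlocal energies, a half-space with normal $\nu$ is calibrated by $\operatorname{sgn}(z\cdot\nu)$ [Ca, Pa]. These calibrations do not fit together at a triple junction, since three signs cannot sum to zero. We therefore first prove coercivity up to a term measuring the presence of a third phase (Section 3). We then control that term by the drop in energy between successive length scales, and remove it by an iteration over scales (Section 4).

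The monotonicity of $E_r$ under doubling of $r$ is from [EO]. The calibration algebra in Section 7 is from [FHLS]. Nonlinear phase indicators are used for Allen–Cahn equations in [FLS, FM]. Comparison with a transported previous iterate is also used in [DS].

## 2. Preliminaries

In Sections 2–6, constants $C$ and $O(\cdot)$ depend only on $d$ and $\sigma$, unless a subscript indicates otherwise. Balls are written $\mathbb B_r(x)$. On $\mathsf H$ we use the scalar product $\langle v,w\rangle=-\frac12v\cdot\sigma w$ and its norm $\|\cdot\|$, so that $\|e_j-e_i\|^2=\sigma_{ij}$.

Let $Z$ be a standard Gaussian vector in $\mathbb R^d$ and $\Phi$ the standard normal distribution function. Put $I=\Phi'\circ\Phi^{-1}$, with $I(0)=I(1)=0$. Then $I(1-s)=I(s)$, $I'=-\Phi^{-1}$, and
$$\int_0^1I=\frac1{4\kappa},\qquad\int_{\mathbb R}\Phi(1-\Phi)=\frac1{2\kappa},\qquad I(s)+s|I'(s)|\le Cs^{3/4}\quad(0<s\le\tfrac12).\tag{4}$$

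For a partition $\chi$, put $S(x,y)=\chi(x)\cdot\sigma\chi(y)$ and $\omega(y)=\int S(x,x+y)\,dx$. By (1), $S$ satisfies the triangle inequality, so $\omega$ is subadditive. We have $E_r=\frac\kappa r\,\mathbb E\,\omega(\sqrt2rZ)$. Hence
$$E_r-E_{2r}=\frac\kappa{2r}\,\mathbb E\big[2\omega(\sqrt2rZ)-\omega(2\sqrt2rZ)\big]\ge0.\tag{5}$$

For $\chi=\bar\chi(0)$, slicing along lines and the triangle inequality give $\omega(y)\le\sum_{i<j}\sigma_{ij}\int_{\Sigma_{ij}}|y\cdot\nu_{ij}|$. Since $\kappa\sqrt2\,\mathbb E|Z_1|=1$, we get $E_r(\bar\chi(0))\le\mathcal A(0)$. This proves the last assertion of the Theorem.

Return to a general $\chi$. For $|y|\le r$, averaging $\omega(y)\le\omega(z)+\omega(y-z)$ over $z\in\mathbb B_r$ gives $\omega(y)\le CrE_r$. By subadditivity, $\omega(y)\le C(r+|y|)E_r$ for all $y$.

Fix $r$, let $u=G_r*\chi$ and $\mu=\frac\kappa ru\cdot\sigma u$, and define
$$m(x)=\int e^{-|z|}\,1_{\{\chi(x+rz)\ne\chi(x)\}}\,dz,$$
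$$\beta(x)=\min_{i<j}\int e^{-|z|}\,1_{\{\chi(x+rz)\notin\{e_i,e_j\}\}}\,dz,\qquad b_r=\frac1r\int\beta\,dx .$$
Thus $\beta$ measures the presence of a third phase near $x$. Since $u(x)=\mathbb E\,\chi(x+rZ)$ and $r\nabla u(x)=\mathbb E[\chi(x+rZ)\otimes Z]$, we have
$$\beta+|u-\chi|+r|\nabla u|\le Cm\le C,\qquad\int m\le CrE_r.\tag{6}$$

**Convention.** In pointwise formulas, $(i,j)$ denotes a measurably chosen pair attaining the minimum in $\beta(x)$. We write
$$s=u_j(x),\qquad p=r\nabla u_j(x),\qquad I=I(s),\qquad\tilde u=(1-s)e_i+se_j .$$
For $k\notin\{i,j\}$ we have $u_k+r|\nabla u_k|\le C\beta$. Together with (4) and (6), this gives
$$u=\tilde u+O(\beta),\qquad r\nabla u=(e_j-e_i)\otimes p+O(\beta),\qquad I^2\le Cs(1-s)\le Cm.\tag{7}$$

## 3. Coercivity up to a three-phase term

The first lemma is a stability estimate for the classical Gaussian inequality $|p|\le I(s)$; compare [BL].

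**Lemma 1.** *Let $v:\mathbb R^d\to[0,1]$ be measurable, $s=\mathbb E\,v(Z)$ and $p=\mathbb E[Zv(Z)]$. For a unit vector $\nu$, define $N_\nu$ by*
$$s(1-s)=\mathbb E\big[v(Z)(2\Phi(Z\cdot\nu)-1)\big]+2N_\nu.\tag{8}$$
*Then $|p|\le I(s)$ and $|p-I(s)\nu|^2\le20N_\nu$.*

*Proof.* We may assume $0<s<1$. Write $Z=Y\nu+Z'$ with $Z'\perp\nu$. Choose $a$ with $\Phi(a)=1-s$, and put $w=1_{\{Y>a\}}-v(Z)$. Then $|w|\le1$, $\mathbb Ew=0$ and $w\,(Y-a)\ge0$. Direct computation gives
$$I(s)\nu-p=\mathbb E[wZ],\qquad N_\nu=\mathbb E[w\,\Phi(Y)]=\mathbb E\big[|w|\,|\Phi(Y)-\Phi(a)|\big].$$

*Tangential part.* Let $U=\mathbb E[\,|w|\mid Z']$. The variable $\Phi(Y)$ is uniform on $(0,1)$ and independent of $Z'$. A density on $\mathbb R$ bounded by $1$ and of mass $U$ has first absolute moment at least $U^2/4$ about any point. Hence $N_\nu\ge\frac14\mathbb EU^2$. For a unit vector $e\perp\nu$,
$$|\mathbb E[w\,Z\cdot e]|^2\le\big(\mathbb E[U|Z'\cdot e|]\big)^2\le4N_\nu .$$

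*Normal part.* Let $R(y)=\mathbb E[w1_{\{Y>y\}}]=-\mathbb E[w1_{\{Y\le y\}}]$. The two expressions show that
$$0\le R(y)\le1-\Phi(|y|)\le2\Phi'(y).$$
By Fubini, $\mathbb E[wY]=\int R$ and $N_\nu=\int R\,\Phi'$. Thus
$$\Big(\int R\Big)^2=2\int R(y)\int_{|y'|>|y|}R(y')\,dy'\,dy\le8\int R(y)\big(1-\Phi(|y|)\big)dy\le16N_\nu .$$
Finally, $I(s)-p\cdot\nu=\int R\ge0$ for every $\nu$, so $|p|\le I(s)$. ∎

**Lemma 2.** *Let $\xi_1,\dots,\xi_P$ be compactly supported $\Lambda$-Lipschitz fields on $\mathbb R^d$ with $|\xi_{kl}|\le1$ for all $k\ne l$. For each partition and each $r>0$ there is a function $X=X_r\ge0$ such that*
$$|p-I\xi_{ij}|^2+(1-|\xi_{ij}|)I^2\le CrX,\tag{9}$$
*and, for every bounded Lipschitz function $\eta$,*
$$\Big|\int\eta\Big(\mu+\sum_k\xi_k\cdot\nabla u_k-X\Big)\Big|\le C\|\eta\|_\infty b_r+C\big(\Lambda\|\eta\|_\infty+\operatorname{Lip}\eta\big)rE_r.\tag{10}$$

*Proof.* At $x$, write $\xi_{ij}=|\xi_{ij}|\nu$ with $|\nu|=1$. Apply Lemma 1 to $v=\chi_j(x+r\,\cdot)$ and set
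$$X=\frac{2\kappa\sigma_{ij}}r\Big((1-|\xi_{ij}|)\,s(1-s)+2|\xi_{ij}|N_\nu\Big).$$
By convexity, $|p-I\xi_{ij}|^2\le|\xi_{ij}|\,|p-I\nu|^2+(1-|\xi_{ij}|)|p|^2$. So (9) follows from Lemma 1 and (7).

For (10), we show that the integrand is a divergence up to the stated errors. Let $L=\Phi(1-\Phi)/\Phi'$. This function is even and bounded, and $L'(y)=1-2\Phi(y)+yL(y)$ is bounded by Mills' inequality. For $|\zeta|\le1$ define
$$W_l(x,\zeta)=\zeta\;\mathbb E\Big[\chi_l(x+rZ)\big(2\kappa L(Z\cdot\zeta/|\zeta|)-1\big)\Big],\qquad W_l(x,0)=0 .$$
This is odd in $\zeta$, its $x$-gradient is jointly continuous, and
$$|W_l|+r|\nabla_xW_l|\le C\int e^{-|z|}\chi_l(x+rz)\,dz.\tag{11}$$

By (4), the factor $2\kappa L-1$ has mean zero. Hence $\sum_lW_l=0$, and we may subtract $\chi_l(x)$ from $\chi_l(x+rZ)$ in the definition. The map $\zeta\mapsto\zeta L(z\cdot\zeta/|\zeta|)$ is $C(1+|z|)$-Lipschitz, so
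$$|W_l(x,\zeta)-W_l(x,\zeta')|\le Cm(x)|\zeta-\zeta'|.\tag{12}$$

Since $(L\Phi')'=(1-2\Phi)\Phi'$, differentiating the kernel and using (8) gives
$$(\operatorname{div}_xW_j)(x,\xi_{ij})=\frac{2\kappa}r|\xi_{ij}|\big(s(1-s)-2N_\nu\big)-\xi_{ij}\cdot\nabla u_j.\tag{13}$$

Now define the compactly supported Lipschitz field
$$J(x)=\sum_{k\ne l}\sigma_{kl}\,u_k(x)\,W_l(x,\xi_{kl}(x)).$$
It does not depend on the choice of pair. By (12), $|J|\le Cm$.

We compute $\operatorname{div}J$ at a.e. $x$. By (12), the variation of the arguments $\xi_{kl}(x)$ contributes $O(\Lambda m)$, so we may freeze them. By (11), each term with $k$ or $l$ outside $\{i,j\}$ contributes $O(\beta/r)$. Moreover,
$$W_i(\cdot,\xi_{ji})=W_j(\cdot,\xi_{ij})+\sum_{l\ne i,j}W_l(\cdot,\xi_{ij}).$$
The two remaining terms therefore contribute $\sigma_{ij}\operatorname{div}_x[(u_i+u_j)W_j(\cdot,\xi_{ij})]+O(\beta/r)$. By (7),
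$$\operatorname{div}J=\sigma_{ij}(\operatorname{div}_xW_j)(x,\xi_{ij})+O(\beta/r+\Lambda m).$$
Also by (7),
$$\mu+\sum_k\xi_k\cdot\nabla u_k=\mu+\sum_k(\xi_k-\xi_i)\cdot\nabla u_k=\frac{2\kappa\sigma_{ij}}rs(1-s)-\sigma_{ij}\xi_{ij}\cdot\nabla u_j+O(\beta/r).$$
Combining these two formulas with (13),
$$\mu+\sum_k\xi_k\cdot\nabla u_k=X+\operatorname{div}J+O(\beta/r+\Lambda m).$$
Multiply by $\eta$, integrate by parts, and use (6). ∎

## 4. Removing the three-phase term

**Lemma 3.** *For every partition and every $r>0$,*
$$b_r\le C\sum_{k\ge0}4^{-k}\big(E_{2^kr}-E_{2^{k+1}r}\big).$$

*Proof.* Write $c=(a+b)/2$ and define the local triangle defect
$$\tau(x,r)=r^{-2d}\iint_{\mathbb B_r(x)\times\mathbb B_r(x)}\big(S(a,c)+S(c,b)-S(a,b)\big)\,da\,db .$$
The integrand is nonnegative. By (1), it is bounded below by a positive constant whenever $\chi(c)$ differs from both $\chi(a)$ and $\chi(b)$. By (5),
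$$\int\tau(x,r)\,dx\le Cr^{-d}\int_{\mathbb B_r}\big(2\omega(y)-\omega(2y)\big)dy\le Cr(E_r-E_{2r}).\tag{14}$$

Let $\theta_l(x,r)$ be the volume fraction of phase $l$ in $\mathbb B_r(x)$. Put $\theta_*=2^{-d-2}$ and $\mathcal L(x,r)=\{l:\theta_l(x,r)\ge\theta_*\}$.

**Step 1.** *If $l\notin\mathcal L(x,r)$, then $\theta_l(x,r/2)\le C\tau(x,r)$.*

Let $c\in\mathbb B_{r/2}(x)$ belong to phase $l$. The set of $y\in\mathbb B_{r/2}$ for which $c+y$ or $c-y$ belongs to phase $l$ has measure at most $2\theta_*|\mathbb B_r|=\frac12|\mathbb B_{r/2}|$. For all other $y$, the defect of $(c-y,c,c+y)$ is bounded below. Integrate over $c$ and $y$.

**Step 2.** *There is $\tau_*>0$ such that $\tau(x,2r)<\tau_*$ implies $\#\mathcal L(x,r)\le2$ and $\mathcal L(x,r)\subset\mathcal L(x,2r)$.*

Rescale so that $\mathbb B_{2r}(x)$ is the unit ball $\mathbb B$. Suppose there is a sequence of counterexamples whose defects tend to zero. A subsequence converges weakly-* in $L^\infty(\mathbb B)$ to a simplex-valued function $v$.

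After a linear change of variables, each of the three terms of $\tau$ is the integral of $S$ against a bounded kernel on $\mathbb B\times\mathbb B$. Such integrals pass to weak-* limits. Hence
$$\iint_{\mathbb B\times\mathbb B}\sum_{k,l,k'}v_k(a)v_l(c)v_{k'}(b)\,(\sigma_{kl}+\sigma_{lk'}-\sigma_{kk'})\,da\,db=0 .$$
By (1), $(1-v_l(a))\,v_l(c)\,(1-v_l(b))=0$ for every $l$ and a.e. $(a,b)$.

Let $U_l=\{v_l<1\}\subset\mathbb B$ and $O_l=\{c:(1_{U_l}*1_{U_l})(2c)>0\}$. The set $O_l$ is open, and $v_l=0$ a.e. on it. So every point of $O_l$ is a density point of $U_l$. Conversely, the midpoint of two density points of $U_l$, possibly equal, lies in $O_l$. Thus $O_l$ is exactly the set of density points of $U_l$. It is open and midpoint convex, hence convex, and $v_l=1-1_{O_l}$ a.e.

So $v$ takes values in $\{e_1,\dots,e_P\}$. Up to null sets, its phase $l$ is the convex set $\bigcap_{k\ne l}O_k$, and the complement of that phase is the convex set $O_l$. By separation, each phase is null, all of $\mathbb B$, or the intersection of $\mathbb B$ with a half-space.

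In the last case, take a point of $\mathbb B$ on the bounding hyperplane. Every phase has density $0$, $\frac12$ or $1$ there, so exactly one other phase has density $\frac12$. The two half-spaces are disjoint near a common boundary point, so they are complementary. Hence $v$ has at most two phases.

Finally, suppose a phase of $v$ has fraction at least $\theta_*$ in $\mathbb B_{1/2}$. If its closure contains the origin, its fraction in $\mathbb B$ is at least $\frac12$. Otherwise it is a cap, whose fraction in $\mathbb B$ is strictly larger than in $\mathbb B_{1/2}$. In both cases its fraction in $\mathbb B$ exceeds $\theta_*$. Volume fractions converge along the subsequence, so this contradicts the choice of counterexamples.

**Step 3.** Put $r_k=2^kr$. Let $k_*\in\{0,1,\dots,\infty\}$ be the first $k$ with $\tau(x,r_{k+1})\ge\tau_*$. By Step 2, the sets $\mathcal L(x,r_k)$ with $k<k_*$ are nested and all lie in one pair of phases. Use this pair as a competitor in $\beta(x)$.

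Split the $z$-integral into the ball $\{|z|<\frac12\}$, indexed by $k=0$, and the annuli $\{2^{k-2}\le|z|<2^{k-1}\}$, $k\ge1$. By Step 1, piece $k<k_*$ contributes at most $C8^{-k}\tau(x,r_k)$. If $k_*<\infty$, the remaining pieces contribute at most $C8^{-k_*}\le C8^{-k_*}\tau(x,r_{k_*+1})/\tau_*$. Therefore
$$\beta(x)\le C\sum_{k\ge0}8^{-k}\tau(x,r_k).$$
Integrate and apply (14). ∎

Write $\operatorname{div}\xi=(\operatorname{div}\xi_k)_{k=1}^P$ and
$$a_r=E_r(\chi)-\int\chi\cdot\operatorname{div}\xi .$$

**Proposition 4 (coercivity).** *There is $\alpha=\alpha(d,\sigma)\in(0,\frac12]$ with the following property. Let $\xi$ be as in Lemma 2, let $\varepsilon\le1$, and suppose $E_\varepsilon(\chi)+\|\operatorname{div}\xi\|_{L^1}\le\Lambda$. Then*
$$a_\varepsilon\ge-C_\Lambda\varepsilon^\alpha,\qquad\int X_\varepsilon+b_\varepsilon\le Ca_\varepsilon+C_\Lambda\varepsilon^\alpha .$$

*Proof.* Let $r$ range over $\varepsilon,2\varepsilon,4\varepsilon,\dots$. By (5), $E_r\le\Lambda$ and $|a_r|\le\Lambda$. From (10) with $\eta=1$ and from (6),
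$$0\le\int X_r\le a_r+Cb_r+C_\Lambda r.\tag{15}$$
Since $E_r-E_{2r}=a_r-a_{2r}$, Lemma 3 and summation by parts give
$$b_r\le C\Big(a_r-\sum_{k\ge1}3\cdot4^{-k}a_{2^kr}\Big).\tag{16}$$
Insert (16) into (15). With $C_*$ the product of the two constants $C$, we obtain
$$-a_r\le\frac{C_*}{1+C_*}\sum_{k\ge1}3\cdot4^{-k}(-a_{2^kr})+C_\Lambda r.\tag{17}$$

The weights $3\cdot4^{-k}$ sum to one. So we can choose $\alpha\in(0,\frac12]$, depending only on $C_*$, such that
$$\lambda:=\frac{C_*}{1+C_*}\sum_{k\ge1}3\cdot4^{-k}2^{k\alpha}<1 .$$
Let $Q=\sup_rr^{-\alpha}(-a_r)_+$, which is finite because $r\ge\varepsilon$. Scales $r\ge1$ contribute at most $\Lambda$. By (17), scales $r<1$ contribute at most $\lambda Q+C_\Lambda$. Hence $Q\le C_\Lambda$, that is, $a_r\ge-C_\Lambda r^\alpha$ at every scale. Insert this into (16), and then use (15), both at $r=\varepsilon$. ∎

## 5. Phase indicators

The dissipation of the scheme controls increments of $u$ in $L^2$. To use it, we replace $\chi$ in the relative entropy by a function $\psi(u)$ whose derivative vanishes in the pure phases.

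Let $\triangle=\operatorname{conv}\{e_1,\dots,e_P\}$ and $\varrho(v)=\min_k|v-e_k|$.

**Lemma 5.** *There is $\psi\in C^1(\triangle;\mathbb R^P)$ with $\psi(e_k)=e_k$ and $D\psi(e_k)=0$ such that, for $v,v'\in\triangle$,*
$$|D\psi(v')-D\psi(v)|\le C|v'-v|^{3/4},\qquad\varrho(v)^{1/4}|D\psi(v')-D\psi(v)|\le C|v'-v|.\tag{18}$$
*At every edge point $v=(1-s)e_k+se_l$, and for $w\in\mathsf H$,*
$$D\psi(v)w=4\kappa I(s)\,\frac{\langle w,e_l-e_k\rangle}{\sigma_{kl}}\,(e_l-e_k).\tag{19}$$

*Proof.* Let $\Theta(s)=4\kappa\int_0^sI$. By (4), $\Theta(1-s)=1-\Theta(s)$.

The affine function $\pi_{kl}(v)=\langle v-e_k,e_l-e_k\rangle/\sigma_{kl}$ equals $0$ at $e_k$ and $1$ at $e_l$. At any other vertex $e_n$ it equals $(\sigma_{kn}+\sigma_{kl}-\sigma_{ln})/(2\sigma_{kl})$, which lies in $(0,1)$ by (1). Away from the vertices, define
$$\psi^{kl}=e_k+\Theta(\pi_{kl})(e_l-e_k),\qquad\zeta_{kl}=\frac{v_k^2v_l^2}{\sum_{a<b}v_a^2v_b^2},\qquad\psi=\sum_{k<l}\zeta_{kl}\psi^{kl}.$$
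These functions are smooth there, and $\psi^{kl}=\psi^{lk}$. On the open edge $(e_k,e_l)$, all weights other than $\zeta_{kl}$ vanish to second order. This gives (19).

Consider a small neighborhood of a vertex, say $e_1$, and derivatives of order $n=0,1,2$. The denominator of $\zeta_{kl}$ is comparable to $\varrho^2$, and $\pi_{1l}$ is comparable to $\varrho$. Using (4),
$$|D^n\zeta_{1l}|\le C\varrho^{-n},\qquad|D^n(\psi^{1l}-e_1)|\le C\varrho^{7/4-n}.$$
For $k,l\ne1$, we have $|D^n\zeta_{kl}|\le C\varrho^{2-n}$, and $\psi^{kl}$ is smooth near $e_1$. Hence $|D^n(\psi-e_1)|\le C\varrho^{7/4-n}$. So $\psi$ extends to the vertices as claimed, and $|D^2\psi|\le C\varrho^{-1/4}$ on $\triangle$.

Integrating along segments gives the first bound in (18). The second follows from the bound on $D^2\psi$ if $|v'-v|\le\varrho(v)/2$, and from the first bound otherwise. ∎

We have $|p|\le I\le C\varrho(\tilde u)^{1/4}$. Thus (6), (7) and Lemma 5 imply
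$$|\psi(u)-\chi|+|D\psi(u)|^2\le Cm,\qquad r\nabla[\psi(u)]=4\kappa I\,(e_j-e_i)\otimes p+O(\beta).\tag{20}$$

## 6. One step of the scheme

From now on $r=\varepsilon:=\sqrt h$. Put $u^n=G_\varepsilon*\chi^n$, and let $K=G_\varepsilon*G_\varepsilon$, the kernel of $e^{h\Delta}$. The dissipation is
$$D_n=\frac{2\kappa}\varepsilon\int\|u^{n+1}-u^n\|^2 .$$
Expanding the quadratic forms and using (2), we find for every partition $v$
$$E_\varepsilon(\chi^{n+1})-E_\varepsilon(\chi^n)+D_n=\frac{2\kappa}\varepsilon\int(\chi^{n+1}-\chi^n)\cdot\sigma K*\chi^n\le\frac{2\kappa}\varepsilon\int(v-\chi^n)\cdot\sigma K*\chi^n.\tag{21}$$
This is the variational principle of [EO]. The choice $v=\chi^n$ gives
$$E_\varepsilon(\chi^N)+\sum_{n<N}D_n\le E_\varepsilon(\chi^0).\tag{22}$$

**Lemma 6.** *Let $B\in C_c^\infty(\mathbb R^d;\mathbb R^d)$ satisfy $\|B\|_{C^1}+\ell\|\nabla^2B\|_\infty\le\Lambda$, where $0<\ell\le1$. Let $u=u^n$ and $M_{ab}=4\kappa\varepsilon\langle\partial_au,\partial_bu\rangle$. If $h$ is small in terms of $\Lambda$, then*
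$$E_\varepsilon(\chi^{n+1})-E_\varepsilon(\chi^n)+D_n\le h\int\Big(\mu\operatorname{div}B+\big(\tfrac12B\otimes B-A\big):M\Big)+C_\Lambda h\,\frac\varepsilon\ell\,E_\varepsilon(\chi^n).$$

*Proof.* Take $v=\chi^n\circ(\mathrm{id}+hB)^{-1}$ in (21). Let $S$ be associated with $\chi^n$, and write $z=x-y$. The right side of (21) becomes
$$\frac{2\kappa}\varepsilon\iint S(x,y)\Big[K(z+hB(x))\det(\mathrm{Id}+hA(x))-K(z)\Big]dx\,dy .$$
Put $w(z)=\varepsilon^{-d}e^{-|z|/\varepsilon}$. By (6), $\iint S\,w\le C\varepsilon E_\varepsilon(\chi^n)$. By Taylor's formula, the bracket equals
$$hK\operatorname{div}B+hB\cdot\nabla K+\tfrac12h^2B\otimes B:\nabla^2K+O_\Lambda(h\varepsilon w).$$

Since $S$ is symmetric and $\nabla K$ is odd, we may replace $2B(x)\cdot\nabla K$ by
$$(B(x)-B(y))\cdot\nabla K=(A(x)z)\cdot\nabla K+O_\Lambda(\varepsilon w/\ell).$$
The Gaussian $K$ satisfies $(Az)\cdot\nabla K=-K\operatorname{tr}A-2hA:\nabla^2K$. Up to the stated error, the right side of (21) is therefore
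$$\frac{\kappa h}\varepsilon\iint S(x,y)\Big[K(z)\operatorname{div}B(x)+h\,(B\otimes B-2A)(x):\nabla^2K(z)\Big].\tag{23}$$

For a bounded Lipschitz function $\eta$,
$$\int\eta\mu=\frac\kappa\varepsilon\iint S\,\eta(x)K+O(\varepsilon E_\varepsilon\operatorname{Lip}\eta),$$
$$\int\eta M_{ab}=2\kappa\varepsilon\iint S\,\eta(x)\,\partial_a\partial_bK+O(\varepsilon E_\varepsilon\operatorname{Lip}\eta).$$
To see this, write the two factors $u(x')$ as convolutions in $x$ and $y$, and replace $\eta(x')$ by $\eta(x)$. Then use $\int\partial_aG_\varepsilon(x'-x)\,\partial_bG_\varepsilon(x'-y)\,dx'=-\partial_a\partial_bK(z)$. The replacement error is controlled by
$$\int|x'-x|\Big(G_\varepsilon(x'-x)G_\varepsilon(x'-y)+h|\nabla G_\varepsilon(x'-x)||\nabla G_\varepsilon(x'-y)|\Big)dx'\le C\varepsilon w(z).$$
Applying the two formulas to (23) proves the lemma. ∎

## 7. Proof of the Theorem

Constants may now depend on the calibrated flow and on $T$, but not on $h$, $n$ or $\chi^0$. By (22) and $\delta\le1$, the energies $E_\varepsilon(\chi^n)$ and the sum $\sum_nD_n$ are bounded. In particular, $\int m\le C\varepsilon$ for every iterate.

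### Step 1. Weights and mollification

Let $\vartheta_k(\cdot,t)$ be the signed distance to $\partial\Omega_k(t)$, negative inside, truncated to $[-1,1]$. The flow of $B$ between times $t$ and $t'$ changes distances by a factor of at most $e^{C|t-t'|}$. By (C0), $\vartheta_k$ is therefore Lipschitz in $(x,t)$, and
$$|D_t\vartheta_k|\le C|\vartheta_k|\quad\text{a.e.}\tag{24}$$
It is constant outside a fixed ball, and $\bar\chi_k\vartheta_k=\min\{\vartheta_k,0\}$. Define
$$V(\chi,t)=\int(\chi-\bar\chi(t))\cdot\vartheta(t)=\sum_k\int|\chi_k-\bar\chi_k||\vartheta_k| .$$
The initial boundaries are Lipschitz and the flow maps are uniformly bi-Lipschitz. So $|\{|\vartheta_k(\cdot,t)|<y\}|\le Cy$ for $0<y\le1$. Hence $\|\chi-\bar\chi\|_{L^1}\le C(y+V/y)$, and optimizing gives
$$\|\chi-\bar\chi(t)\|_{L^1}\le C(V^{1/2}+V).\tag{25}$$

By (C1) and the divergence theorem, $\mathcal A(t)=\int\bar\chi\cdot\operatorname{div}\xi\le C$.

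Now mollify $\xi_k$ and $B$ in space at scale $\ell=\varepsilon^{1/2}$, and keep the same names for the mollified fields. They satisfy $|\xi_{kl}|\le1$. The fields and the derivatives $\nabla\xi_k,\partial_t\xi_k,\nabla B$ are uniformly bounded, and one further space derivative costs a factor $C/\ell$. The fields change by $O(\ell)$, so
$$\int\bar\chi(t)\cdot\operatorname{div}\xi(t)=\mathcal A(t)+O(\ell).\tag{26}$$
For the same reason, (24) holds with an additional error $O(\ell)$ supported in a fixed ball.

Each product in (C2)–(C3) consists of one bounded factor and of factors that are Lipschitz in $x$. Mollification therefore commutes with these products up to $O(\ell)$. Also, (C1) gives $\rho_{kl}^2\le C(1-|\xi_{kl}|+\ell)$, and $|\vartheta_k|,|\vartheta_l|\le\rho_{kl}$. Thus, for all $k\ne l$,
$$|D_t\xi_{kl}+A^T\xi_{kl}|^2+|B\cdot\xi_{kl}+\operatorname{div}\xi_{kl}|^2+|\xi_{kl}\cdot D_t\xi_{kl}|+|\vartheta_k-\vartheta_l|^2\le C(1-|\xi_{kl}|+\ell).\tag{27}$$

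### Step 2. The relative entropy

Put $t_n=nh$ and $f=\operatorname{div}\xi-\vartheta$. With $u=G_\varepsilon*\chi$, define
$$F(\chi,t)=E_\varepsilon(\chi)-\int\psi(u)\cdot\operatorname{div}\xi(t)+\int(\psi(u)-\bar\chi(t))\cdot\vartheta(t).$$
Fix $n$, and write $u=u^n$ and $\psi=\psi(u^n)$. The quantities $a_\varepsilon,X,b_\varepsilon,V$ refer to $\chi^n$ and to the fields at time $t$.

By (20), $F(\chi^n,t)=a_\varepsilon+V+O(\varepsilon)$. Since $\bar\chi_k\vartheta_k=\min\{\vartheta_k,0\}$, this function is Lipschitz in $t$, with
$$\partial_tF(\chi^n,t)=\sum_k\int\partial_t\xi_k\cdot\nabla\psi_k+\int(\psi-\bar\chi)\cdot\partial_t\vartheta.\tag{28}$$
By (6), the right side is uniformly bounded.

Let $\mathcal F_n=F(\chi^n,t_n)+C_1\varepsilon^\alpha$. If $C_1$ is large, Proposition 4 gives
$$|a_\varepsilon|+V+\int X+b_\varepsilon+\varepsilon^\alpha\le C\mathcal F_n\qquad\text{for }t\in[t_n,t_{n+1}]\cap[0,T].\tag{29}$$
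Since $\alpha\le\frac12$, the errors $\ell=\varepsilon/\ell=\varepsilon^{1/2}$ are also bounded by $C\mathcal F_n$. In Steps 3–5, assume $t_{n+1}\le T$ and $t\in(t_n,t_{n+1})$.

### Step 3. Changing the time

The field
$$\xi_k\operatorname{div}B+(B\cdot\nabla)\xi_k-B\operatorname{div}\xi_k-A\xi_k$$
is the divergence of the antisymmetric matrix $\xi_k\otimes B-B\otimes\xi_k$. It is therefore divergence free, and its integral against $\nabla\psi_k$ vanishes. We add this null Lagrangian to (28).

Next, $\int\bar\chi_k\operatorname{div}(\vartheta_kB)=0$, so
$$\int(\psi_k-\bar\chi_k)\partial_t\vartheta_k=\int(\psi_k-\bar\chi_k)(D_t\vartheta_k+\vartheta_k\operatorname{div}B)+\int\vartheta_kB\cdot\nabla\psi_k .$$
The first integral on the right is $O(V+\ell)$, by (20) and (24).

Define $g(x,t)\in\mathsf H$ by
$$\langle g,w\rangle=f(x,t)\cdot D\psi(u(x))w\qquad(w\in\mathsf H).$$
Then $\sum_kf_kB\cdot\nabla\psi_k=\langle g,(B\cdot\nabla)u\rangle$, and (28) yields
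$$\partial_tF(\chi^n,t)\le\int\Big[\operatorname{div}B\sum_k\xi_k\cdot\nabla\psi_k+\sum_k(D_t\xi_k-A\xi_k)\cdot\nabla\psi_k-\langle g,(B\cdot\nabla)u\rangle\Big]+C\mathcal F_n.\tag{30}$$

### Step 4. Changing the iterate

Let $U=u^{n+1}-u^n$. By (18) and Young's inequality,
$$\begin{aligned}
-\int f(t_{n+1})\cdot\big(\psi(u^{n+1})-\psi(u^n)\big)&\le-\int\langle g(t_{n+1}),U\rangle+C\int|U|^{7/4}\\
&\le D_n+\frac h{8\kappa\varepsilon}\int\|g(t_{n+1})\|^2+C\int|U|^{7/4}.
\end{aligned}$$
We have $|f(t_{n+1})-f(t)|\le Ch/\ell$ and $\int|D\psi(u)|^2\le C\varepsilon$. Replacing $g(t_{n+1})$ by $g(t)$ in the last line therefore costs at most $Ch^2/\ell$.

To estimate the remainder, note that $\int|U|^2\le C\varepsilon D_n$. Since $|\chi^{n+1}-\chi^n|\in\{0,\sqrt2\}$, (6) gives
$$\int|U|\le\int|\chi^{n+1}-\chi^n|^2\le C\int|U|^2+C\varepsilon\le C\varepsilon .$$
The inequality $y^{7/4}\le\varepsilon^{3/2}y+\varepsilon^{-1/2}y^2$ for $y\ge0$ now implies $\int|U|^{7/4}\le C\varepsilon^{1/2}(h+D_n)$.

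Add Lemma 6 with the field $B(\cdot,t)$. The leading terms $D_n$ cancel, and we obtain
$$F(\chi^{n+1},t_{n+1})-F(\chi^n,t_{n+1})\le h\int\Big[\mu\operatorname{div}B+\big(\tfrac12B\otimes B-A\big):M+\frac{\|g\|^2}{8\kappa\varepsilon}\Big]+C\varepsilon^{1/2}(h+D_n).$$
Average this over $t\in(t_n,t_{n+1})$ and add the time integral of (30). Since $\frac12B\otimes B:M=2\kappa\varepsilon\|(B\cdot\nabla)u\|^2$, three of the terms form a square. The result is
$$\mathcal F_{n+1}-\mathcal F_n\le\int_{t_n}^{t_{n+1}}\!\!\int(R_1+R_2+R_3)\,dx\,dt+Ch\mathcal F_n+C\varepsilon^{1/2}D_n,\tag{31}$$
where
$$\begin{aligned}
R_1&=\operatorname{div}B\,\Big(\mu+\sum_k\xi_k\cdot\nabla\psi_k\Big),\\
R_2&=\frac{2\kappa}\varepsilon\Big\|\varepsilon(B\cdot\nabla)u-\frac g{4\kappa}\Big\|^2,\\
R_3&=-A:M+\sum_k(D_t\xi_k-A\xi_k)\cdot\nabla\psi_k .
\end{aligned}$$

### Step 5. The three remainders

**The term $R_1$.** We have $\int|\psi(u)-u|\le C\varepsilon$. After integration by parts, replacing $\nabla\psi_k$ by $\nabla u_k$ costs $O(\varepsilon/\ell)$. Then (10) with $\eta=\operatorname{div}B$ gives
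$$\int R_1\le C\Big(\int X+b_\varepsilon+\frac\varepsilon\ell\Big)\le C\mathcal F_n .$$

For the other two terms we work pointwise, with the pair $(i,j)$ of Section 2. Put $q=p-I\xi_{ij}$.

**The term $R_2$.** By (7), (18) and (19),
$$\frac g{4\kappa}=I\,\frac{f_j-f_i}{\sigma_{ij}}(e_j-e_i)+O(\beta^{3/4}).$$
Hence
$$\varepsilon(B\cdot\nabla)u-\frac g{4\kappa}=\Big[B\cdot q+I\Big(B\cdot\xi_{ij}+\operatorname{div}\xi_{ij}-\frac{\vartheta_i-\vartheta_j}{\sigma_{ij}}\Big)\Big](e_j-e_i)+O(\beta^{3/4}).$$
Since $\beta$ is bounded, (9) and (27) give $R_2\le CX+C(\ell I^2+\beta)/\varepsilon$.

**The term $R_3$.** By (7) and (20),
$$\begin{aligned}
R_3&=-\frac{4\kappa\sigma_{ij}}\varepsilon\Big[p\cdot Ap+I\,p\cdot(D_t\xi_{ij}-A\xi_{ij})\Big]+O(\beta/\varepsilon)\\
&=-\frac{4\kappa\sigma_{ij}}\varepsilon\Big[q\cdot Aq+I\,q\cdot(D_t\xi_{ij}+A^T\xi_{ij})+I^2\,\xi_{ij}\cdot D_t\xi_{ij}\Big]+O(\beta/\varepsilon).
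\end{aligned}$$
Young's inequality, (9) and (27) again give $R_3\le CX+C(\ell I^2+\beta)/\varepsilon$.

By (7), $\int I^2\le C\varepsilon$. So (29) yields $\int(R_2+R_3)\le C\mathcal F_n$.

### Step 6. Conclusion

Inequality (31) becomes
$$\mathcal F_{n+1}\le(1+Ch)\mathcal F_n+C\varepsilon^{1/2}D_n .$$
By (26) and the definition of $\delta$, we have $\mathcal F_0\le C(\delta+\varepsilon^\alpha)$. The discrete Gronwall inequality and (22) give $\mathcal F_n\le C(\delta+\varepsilon^\alpha)$ whenever $t_n\le T$.

By (29), the same bound holds for $V$ and $|a_\varepsilon|$ at time $t_n$. Then (25) gives
$$\|\chi^n-\bar\chi(t_n)\|_{L^1}\le C\big(\delta^{1/2}+\varepsilon^{\alpha/2}\big).$$
Finally, by (26),
$$|E_\varepsilon(\chi^n)-\mathcal A(t_n)|\le|a_\varepsilon|+C\|\chi^n-\bar\chi(t_n)\|_{L^1}+C\ell .$$
Since $\varepsilon=\sqrt h$, this proves (3) with $\gamma=\alpha/4$. ∎
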